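\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\sphere{\mathbb{S}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\cB{{\mathcal B}}
\newcommand\cE{{\mathcal E}}
\newcommand\cI{{\mathcal I}}
\newcommand\cN{{\mathcal N}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\cX{{\mathcal X}}
\newcommand\CI{{\mathcal C}^{\infty}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\rN{r_{\mathrm N}}
\newcommand\mN{m_{\mathrm N}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\begin{document}

\title[Asymptotics of large self-gravitating waves]
{Asymptotics of large spherically symmetric self-gravitating waves with a
positive cosmological constant}
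\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The future asymptotics of all smooth spherically symmetric solutions of the
Einstein-scalar field equations on $\sphere^1\times\sphere^2$, with a positive
cosmological constant, are determined. No smallness is assumed. Unless the
solution is vacuum, each observer meets a curvature singularity, or sees the
space-time approach de Sitter space, or sees it converge exponentially,
uniformly up to both horizons, to de Sitter-Schwarzschild or Nariai space. For
generic data Nariai space does not occur and there are finitely many black
holes. Thus the final state, cosmic no-hair and $C^2$ strong cosmic censorship
conjectures hold in this class.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the late time behavior of a wave of arbitrary size
which is coupled to gravity, in the presence of a positive cosmological constant.
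With the normalization $\Lambda=3$ the equations are
\begin{equation}\label{eq:ESF}
\Ric(g)=3g+2\,d\phi\otimes d\phi,\qquad \square_g\phi=0.
\end{equation}
The basic solutions, with $\phi$ constant, are the de Sitter-Schwarzschild
metrics
\begin{equation}\label{eq:SdS}
g_m=-\mu_m\,dt^2+\mu_m^{-1}dr^2+r^2d\omega^2,\qquad \mu_m=1-r^2-\frac{2m}r.
\end{equation}
Set $\rN=3^{-1/2}$ and $\mN=3^{-3/2}$. If $0<m<\mN$ then $\mu_m$ has one root in
$(0,\rN)$, the black hole horizon, and one in $(\rN,1)$, the cosmological
horizon. As $m\to\mN$ the static region between them converges to the static
region of Nariai space, which is the product of a two-dimensional de Sitter
space and a sphere, both of radius $\rN$. We write $g_{\mN}$ for the Nariai
metric.

Melrose, S\'a Barreto and Vasy \cite{MSV} showed that linear waves on
\eqref{eq:SdS} converge exponentially to a constant, uniformly up to both
horizons. Behind such results lie two nonlinear conjectures. One is that the
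exterior of a black hole settles down to a stationary state, however large the
initial disturbance. The other, the cosmic no-hair conjecture \cite{GH}, is that
generically the rest of the expanding universe approaches de Sitter space. We
prove both for \eqref{eq:ESF} in spherical symmetry.

Consider smooth spherically symmetric initial data on
$\sphere^1\times\sphere^2$, the topology of a compact Cauchy surface of de
Sitter-Schwarzschild space. Their maximal globally hyperbolic future development
is $\cQ\times\sphere^2$, with
\begin{equation}\label{eq:metric}
g=-\Omega^2\,du\,dv+r^2\,d\omega^2.
\end{equation}
Here $\cQ$ is a relatively open subset of the half cylinder
$\{u+v\geq0\}/\!\sim$, where $(u,v)\sim(u+L,v-L)$, and it contains the causal
past of each of its points. The functions $\Omega>0$, $r>0$ and $\phi$ are smooth
on $\cQ$. Let $\cB$ be the boundary of $\cQ$ in the half cylinder. The causal
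past $J^-(p)$ of $p\in\cB$ is the region seen by an observer who ends at $p$,
together with its boundary. Limits at $p$ are always taken within $J^-(p)$.

If $\phi$ is constant the solution is given by Birkhoff's theorem. All other
solutions are described by our main result.

\begin{thm}\label{thm:main}
Suppose that $\phi$ is not constant. Then $\cB$ is an acausal circle, and it is
the disjoint union of three sets $\cS$, $\cI$, $\cT$ with the following
properties.
\begin{enumerate}
\item At $p\in\cS$ we have $r\to0$ and $R_{abcd}R^{abcd}\geq4r^{-4}$. Causal
curves ending at $p$ have finite length.
\item At $p\in\cI$ we have $r\to\infty$, and $g$ is asymptotic to the de Sitter
metric: for suitable positive multiples $U$, $V$ of $u(p)-u$, $v(p)-v$,
\[
g=(U+V)^{-2}\big(-4\,dU\,dV+d\omega^2+o(1)\big).
\]
In the corresponding orthonormal frame $d\phi=O(r^{-1})$, and the curvature
tensor is that of de Sitter space up to $O(r^{-2})$.
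\item At $p\in\cT$ both null rays ending at $p$ are complete. There are
$m\in(0,\mN]$, $\phi_\infty\in\RR$ and $\sigma>0$ such that
\[
g-g_m=O(e^{-\sigma t}),\qquad \phi-\phi_\infty=O(e^{-\sigma t}),
\]
with all derivatives, uniformly up to these two rays.
\end{enumerate}
The sets $\cS$ and $\cI$ are open. A point of $\cT$ with $m<\mN$ has an arc of
$\cS$ on one side and an arc of $\cI$ on the other.
\end{thm}

The estimates in (3) hold in two overlapping charts of Eddington-Finkelstein
type, one for each horizon. The precise statement is Theorem~\ref{thm:temporal}.
The points of $\cT$ with $m=\mN$ will be called \emph{Nariai points}.

Let $\cX$ be the set of smooth spherically symmetric solutions of the constraint
equations on $\sphere^1\times\sphere^2$ for which $\phi$ is not constant in the
development. With the $\CI$ topology it is a Baire space.

\begin{thm}\label{thm:generic}
For a residual set of data in $\cX$ there are no Nariai points. For these data
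$\cT$ is finite. Hence every observer who lives for an infinite proper time
either remains in one of finitely many black hole exteriors, each converging
exponentially to a non-degenerate de Sitter-Schwarzschild space, or sees the
space-time approach de Sitter space.
\end{thm}

Strong cosmic censorship needs no genericity beyond the presence of matter.

\begin{cor}\label{cor:SCC}
For all data in $\cX$, each future inextendible timelike geodesic is either future
complete, or the Kretschmann scalar tends to infinity along it. The maximal
globally hyperbolic development has no proper extension as a $C^2$ Lorentzian
manifold.
\end{cor}

\begin{rem}
The restrictions are spherical symmetry and, for the global statements, the
absence of a center of symmetry. Theorem~\ref{thm:temporal} only involves a
characteristic rectangle, so it also applies to black holes which form from data
with a regular center. Without spherical symmetry the list in
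Theorem~\ref{thm:main} would be incomplete, since other static solutions exist
\cite{LR,Ozuch}.
\end{rem}

Decay of linear waves on \eqref{eq:SdS} was proved in \cite{BH,DR-SdS,MSV}. These
works led to the nonlinear stability theorem of Hintz and Vasy \cite{HV}; see
\cite{Hintz,HPV} for recent progress at large angular momentum. Those results
require no symmetry but are perturbative. For large spherically symmetric data
with $\Lambda=0$, the structure of the development and the approach to
Schwarzschild space are due to Christodoulou \cite{Ch87,Ch91}, and the rate to
Dafermos and Rodnianski \cite{DR-Price}.

For \eqref{eq:ESF} itself, Costa, Alho and Nat\'ario \cite{CAN} treated small
data. Costa, Nat\'ario and Oliveira \cite{CNO} proved de Sitter asymptotics
beyond a cosmological horizon, on which they assume convergence to a
non-degenerate black hole. Closest to our global statements is the work of
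Dafermos and Rendall \cite{DRe} on collisionless matter. They describe the
possible boundary components for spherically symmetric data on
$\sphere^1\times\sphere^2$ with $\Lambda>0$, and find that degenerate horizons
are the remaining obstruction to cosmic censorship. The formation of degenerate
black holes is studied in \cite{Tapia}. That Nariai asymptotics should be
exceptional is suggested by the perturbative, homogeneous and numerical studies
\cite{Beyer,Bousso}. For cosmic no-hair theorems in other symmetry classes see
\cite{AR,Wald}.

Since the data are large there is no background to perturb. Instead we start
from a horizon, where Raychaudhuri's equation forces the flux of $\phi$ to be
finite, and solve the equations \emph{sideways}. Because of the red-shift this
problem is stable, and in affine null coordinates it is equally stable for
degenerate horizons. This gives convergence almost up to the second horizon. The
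remaining region, seen sideways, is a blue-shift region like the one near the
Cauchy horizon of a charged black hole \cite{Daf}. We cross it using only a square
integrable flux, by an $L^1$ estimate. Once the two horizons have been connected,
the Hawking mass gives the exponential rate. The uses of the red-shift and of
the mass go back to \cite{Ch87,DR-Price}. Theorem~\ref{thm:generic} is proved by
an argument of Sard type: along a suitable curve of data, the parameter is a
H\"older function of the position of a Nariai point, with exponent larger than
one.

Section~\ref{sec:geometry} contains the equations and treats the points of $\cS$
and $\cI$. The estimates on the two sides of a horizon are in
Section~\ref{sec:horizon}, and Section~\ref{sec:temporal} derives from them the
asymptotics at $\cT$. Theorem~\ref{thm:main} and Corollary~\ref{cor:SCC} are
proved in Section~\ref{sec:boundary}, and Theorem~\ref{thm:generic} in
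Section~\ref{sec:generic}. We take for granted local existence, uniqueness and
Cauchy stability for the spacelike and characteristic initial value problems.

\section{Geometry}\label{sec:geometry}

We work on the universal cover of the cylinder. A \emph{ray} is a line on which
$u$ or $v$ is constant. The letters $c$ and $C$ denote positive constants which
may depend on the solution.

\subsection{The equations}
Put $\psi=\log(r\Omega^2)$. For the metric \eqref{eq:metric} the system
\eqref{eq:ESF} reads
\begin{gather}
(rr_u)_v=(rr_v)_u=\tfrac14\Omega^2(3r^2-1),\label{eq:r}\\
(\Omega^{-2}r_u)_u=-r\Omega^{-2}\phi_u^2,\qquad
(\Omega^{-2}r_v)_v=-r\Omega^{-2}\phi_v^2,\label{eq:Ray}\\
(r\phi_u)_v=-r_u\phi_v,\qquad (r\phi_v)_u=-r_v\phi_u,\label{eq:phi}\\
\psi_{uv}=\tfrac14\Omega^2(3+r^{-2})-2\phi_u\phi_v.\label{eq:psi}
\end{gather}
By \eqref{eq:Ray}, $r$ is a concave function of the affine parameter on each
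ray. So once $r$ has a negative derivative it keeps decreasing. On a null
segment the minimum of $r$ is attained at an end point, and its total variation
is at most twice its maximum.

The Hawking mass $m$ is defined by
$\mu=g(\nabla r,\nabla r)=-4\Omega^{-2}r_ur_v=1-r^2-2m/r$. It satisfies
\begin{equation}\label{eq:m}
m_u=-2r^2\Omega^{-2}r_v\phi_u^2,\quad m_v=-2r^2\Omega^{-2}r_u\phi_v^2,\quad
r_{uv}=\tfrac12\Omega^2\Big(r-\frac m{r^2}\Big).
\end{equation}
The components of the curvature tensor are $(1-\mu)/r^2$, the tensor
$r^{-1}\nabla^2r$ on $\cQ$, and the Gauss curvature of $\cQ$,
\begin{equation}\label{eq:K}
K=(1-\mu)/r^2+g(\nabla\phi,\nabla\phi).
\end{equation}
The $uu$ and $vv$ components of $\nabla^2r$ are both non-positive, so
$\langle\nabla^2r,\nabla^2r\rangle\geq0$. Hence
\begin{equation}\label{eq:Kretschmann}
R_{abcd}R^{abcd}=4K^2+\frac{4(1-\mu)^2}{r^4}
+\frac8{r^2}\langle\nabla^2r,\nabla^2r\rangle\geq\frac{4(1-\mu)^2}{r^4}.
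\end{equation}

The following estimate does not depend on the time orientation. Let $R$ be
either a characteristic rectangle, with $\Sigma$ the union of two adjacent sides,
or a triangle with two null sides, with $\Sigma$ its third side. Set
\[
Z(u)=\sup_vr|\phi_u|,\qquad \Theta(v)=\sup_ur|\phi_v|,
\]
the suprema being taken in $R$.

\begin{lemma}\label{lem:L1}
Suppose that $|r_u|/r\leq B(u)+k(u,v)$ and $|r_v|/r\leq A(v)+k(u,v)$ in $R$, where
$A,B,k\geq0$, $\|A\|_{L^1}+\|B\|_{L^1}\leq C_0$, and the integral of $k$ over
each null segment is at most $\delta_0=(4C_0+2)^{-1}$. Then, with $C$ depending
only on $C_0$,
\[
\|Z\|_{L^1}+\|\Theta\|_{L^1}\leq CI,\qquad
I=\int_\Sigma r\big(|\phi_u|\,|du|+|\phi_v|\,|dv|\big).
\]
In particular $\iint_Rr^2|\phi_u\phi_v|\,du\,dv\leq C^2I^2$.
\end{lemma}

\begin{proof}
Reflect the coordinates so that both increase away from $\Sigma$. Let
$\alpha(v)$ and $\beta(u)$ be primitives of $A$ and $B$ with values in $[0,C_0]$.
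Define $\hat Z$ and $\hat\Theta$ like $Z$ and $\Theta$, with the weight
$e^{-2\alpha-2\beta}$ inserted, and put
\[
X=\sup_v\int^ve^{-2(\alpha(v)-\alpha(v'))}\hat\Theta(v')\,dv',\qquad
X'=\sup_u\int^ue^{-2(\beta(u)-\beta(u'))}\hat Z(u')\,du'.
\]
By \eqref{eq:phi},
\[
\hat Z\leq r|\phi_u|\big|_\Sigma+BX+\int k\hat\Theta\,dv,\qquad
\hat\Theta\leq r|\phi_v|\big|_\Sigma+AX'+\int k\hat Z\,du.
\]
With $S=\|\hat Z\|_{L^1}+\|\hat\Theta\|_{L^1}$ this gives
$X+X'\leq I+\frac12(X+X')+\delta_0S$ and $S\leq I+C_0(X+X')+\delta_0S$. Therefore
$S\leq(4C_0+2)I$.
\end{proof}

\subsection{First singular points}
We call $p=(u_1,v_1)\in\cB$ a \emph{first singular point} if
$R\setminus\{p\}\subset\cQ$ for some rectangle $R=[u_0,u_1]\times[v_0,v_1]$. The
rectangle will be shrunk freely. Its future sides, without $p$, are
$H_1\subset\{u=u_1\}$ and $H_2\subset\{v=v_1\}$. The next lemma is the extension
principle of \cite{DRe,Kommemi} for our system.

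\begin{lemma}\label{lem:ext}
At a first singular point it is impossible that $c\leq r\leq C$ on
$R\setminus\{p\}$ and $\iint_R\Omega^2\,du\,dv<\infty$.
\end{lemma}

\begin{proof}
Otherwise, by \eqref{eq:r}, Lemma~\ref{lem:L1} applies on compact subrectangles
with $k=0$, $B=C(1+\int\Omega^2dv)$ and $A=C(1+\int\Omega^2du)$. So
$\phi_u\phi_v$ is integrable, and $\psi$ is bounded by \eqref{eq:psi}. Then
\eqref{eq:r}, \eqref{eq:phi} and \eqref{eq:psi} bound $dr$, $d\phi$ and $d\psi$ in
turn. Higher derivatives satisfy linear transport equations and are bounded by
induction. The solution thus extends smoothly to $p$, so $p\in\cQ$.
\end{proof}

\begin{lemma}\label{lem:types}
A first singular point is of exactly one of the following types.
\begin{itemize}
\item[($\cS$)] $r_u<0$ and $r_v<0$ on $R\setminus\{p\}$ for small $R$, and $r\to0$
at $p$.
\item[($\cI$)] $H_1$ and $H_2$ are complete, and $r\to\infty$ on both.
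\item[($\cT$)] $H_1$ and $H_2$ are complete, and $r$ is bounded on at least one.
\end{itemize}
In the last two cases $r$ is non-decreasing along both rays, and $r\geq c$ on
$R\setminus\{p\}$.
\end{lemma}

\begin{proof}
Suppose that $r_v<0$ somewhere on $H_1$. After shrinking $R$ we have
$\Omega^{-2}r_v\leq-c$ on $v=v_0$, hence throughout by \eqref{eq:Ray}. So
$r\leq C$ and $\iint\Omega^2\leq C\iint|r_v|<\infty$. By Lemma~\ref{lem:ext},
$\inf r=0$. Since $r(u,v)\geq r(u,v_1)$, it follows that $r_u<0$ somewhere on
$H_2$, and hence on all of a smaller rectangle. This is type $\cS$. The same
holds with $u$ and $v$ exchanged.

Otherwise $r$ is non-decreasing on both rays, and
$r(u,v)\geq\min(r(u,v_0),r(u,v_1))\geq c$. Suppose $H_1$ has finite affine length,
and reparametrize $v$ so that $\Omega=1$ on it. By \eqref{eq:Ray}, $r$ and $r_v$
are bounded on $H_1$ and $\phi_v\in L^2\subset L^1$ there. Let
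$u_1-u_0=\delta$ be small. As long as $r$ and $\Omega$ are within a factor $2$ of
their values on $H_1$ at the same $v$, \eqref{eq:r} bounds $r_u$ and $r_v$.
Lemma~\ref{lem:L1}, with $\Sigma$ contained in $H_1\cup\{v=v_0\}$, then bounds
$\|\Theta\|_{L^1}$, and \eqref{eq:phi}, \eqref{eq:psi} bound $\phi_u$ and
$\psi_u$. So $r$ and $\Omega$ differ from their values on $H_1$ by $O(\delta)$. By
continuity this holds for all $v<v_1$, which contradicts Lemma~\ref{lem:ext}.
Thus $H_1$, and likewise $H_2$, is complete.
\end{proof}

\subsection{Singular points and de Sitter points}
Let $H=\{u=u_1,\ v<v_1\}$, with $v_1\leq\infty$, be a future inextendible ray of
$\cQ$. A \emph{strip beyond $H$} is a set $[u_1,u_*]\times[v_0,v_1)$ with
$u_*>u_1$, and similarly for rays of the other family. To exclude null segments
from $\cB$ we shall show that $\cQ$ contains no such strip.

\begin{lemma}\label{lem:S}
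At a point of type $\cS$ the assertions of Theorem~\ref{thm:main}(1) hold, and
$\cQ$ contains no strip beyond $H_1$ or $H_2$.
\end{lemma}

\begin{proof}
The curvature bound follows from \eqref{eq:Kretschmann} since $\mu<0$. The length
of a causal curve is at most $\int(\Omega^2du+dv)\leq C\int(|r_u|\,du+dv)<\infty$.
Take $v_0$ so late that $r<\rN$ and $r_u<0$ on $H_1$. By \eqref{eq:Ray} the same
would hold on a strip beyond $H_1$, so $rr_u\leq-c$ there by \eqref{eq:r}. Then
$r^2\geq2c(u_*-u_1)$ on $H_1$, which is false.
\end{proof}

Where $r_u,r_v>0$ and $r\geq3m$, equation \eqref{eq:m} gives
\begin{equation}\label{eq:nu}
\nu:=\frac{r_{uv}}{r_ur_v}=\frac{2(r-m/r^2)}{r^2-1+2m/r}\geq\frac2r,\qquad
\pa_v\log\frac{r_u}{r^2}=\Big(\nu-\frac2r\Big)r_v\geq0.
\end{equation}

\begin{lemma}\label{lem:I}
If $r\to\infty$ along a ray $H$, then $\cQ$ contains no strip beyond $H$, and
$r>1$ on the intersection of $\cQ$ with some such strip. At a point of type $\cI$
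the assertions of Theorem~\ref{thm:main}(2) hold.
\end{lemma}

\begin{proof}
By concavity $H$ is complete and $r_v>0$ on it. By \eqref{eq:r}, $rr_u\to+\infty$
on $H$, so $m$ is eventually non-increasing there. Hence for a late $v_0$ we have
$r_u,r_v>0$ and $\min r>\max(1,3\max m)$ on a short segment of $\{v=v_0\}$ about
$u_1$. By \eqref{eq:r}, \eqref{eq:m} and continuity, $r_u,r_v>0$ and
$r>\max(1,3m)$ on the part of the corresponding strip which lies in $\cQ$. There
$-(1/r)_u\geq c$ by \eqref{eq:nu}. So $c(u-u_1)\leq1/r(u_1,v)$, which tends to
$0$. This proves the first statement.

At a point of type $\cI$ the same inequalities hold on a small rectangle $R$,
because $r_v(u_0,v_1)>0$ implies $r_v>0$ on the side $u=u_0$. By \eqref{eq:phi},
$y=r^2\phi_u/r_u$ and $z=r^2\phi_v/r_v$ satisfy
\[
y_v=-\frac{r_v}r\big((r\nu-1)y+z\big),\qquad
z_u=-\frac{r_u}r\big((r\nu-1)z+y\big).
\]
As $r\nu-1\geq1$, both are bounded by the maximum of $|y|$ and $|z|$ on the past
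sides of $R$. Next, $\pa_u\log(\Omega^2/r_u)=y^2r^{-3}r_u$ has bounded integral,
and similarly with $v$. So $\Omega^2$, $r_u$, $r_v$ and $|\mu|$ are comparable.
They are comparable to $r^2$, since $|\mu|\leq r^2+C$ and $r_u\geq cr^2$. Thus
$\phi_u$ and $\phi_v$ are bounded, and $m_u=\frac12\mu r^{-2}y^2r_u$ gives
$m=O(r)$. The claims about $d\phi$ and the curvature follow from
\eqref{eq:Ray}, \eqref{eq:m} and \eqref{eq:K}.

Finally $\nu-2/r=O(r^{-3})$, so by \eqref{eq:nu} the functions $r_u/r^2$ and
$r_v/r^2$ have positive limits $c_1$, $c_2$ at $p$. With $U=c_1(u_1-u)$ and
$V=c_2(v_1-v)$ we obtain $r(U+V)\to1$ and $\Omega^2/r^2\to4c_1c_2$.
\end{proof}

\section{Horizon estimates}\label{sec:horizon}

A \emph{horizon} is a future complete ray on which $r$ is bounded. In this
section $H=\{u=u_1\}$ is any horizon. By concavity $r$ increases along it to a
limit $r_1$.

\subsection{Affine null coordinates}
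Replace $v$ by $t$, the logarithm of an affine parameter on $H$, and put
$\lambda=\frac12\int_u^{u_1}\Omega^2\,du$. Then
\begin{equation}\label{eq:affine}
g=-f\,dt^2+2\,dt\,d\lambda+r^2d\omega^2 .
\end{equation}
We write $'$ for $\pa_\lambda$, and $D=\pa_t+\frac12f\pa_\lambda$ for the
derivative in $t$ at fixed $u$. Thus $D\lambda=f/2$ and $D\log\Omega^2=f'/2$. On
$H=\{\lambda=0\}$ we have $f=0$ and $f'=2$. The equations take a nested form,
familiar from numerical work \cite{CY}:
\begin{equation}\label{eq:nested}
\begin{gathered}
r''=-r\phi'^2,\qquad (rDr)'=\tfrac12(1-3r^2),\qquad (rD\phi)'=-Dr\,\phi',\\
f''=-2K=-2r^{-2}(1-2r'Dr)-4\phi'D\phi,
\end{gathered}
\end{equation}
together with the transport equations
\begin{equation}\label{eq:transport}
(D+\tfrac12f')(r\phi')=-r'D\phi,\qquad (D+\tfrac12f')(rr')=\tfrac12(1-3r^2).
\end{equation}

Let $a(t)=\pa_t\phi|_H$. On $H$, equation \eqref{eq:Ray} says
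$r_{tt}-r_t=-ra^2$, and the affine slope $e^{-t}r_t$ tends to $0$. So
\begin{equation}\label{eq:flux}
r_t=\int_t^\infty e^{t-s}ra^2\,ds,\qquad
r_1-r=\int_t^\infty(1-e^{t-s})\,ra^2\,ds\qquad\text{on }H.
\end{equation}
Hence $a\in L^2$. Using \eqref{eq:transport} as well, we find that on $H$
\begin{equation}\label{eq:onH}
r_t\to0,\qquad r'\to b:=\frac{1-3r_1^2}{2r_1},\qquad \phi'\to0.
\end{equation}

The stationary solution with these limiting values is
\begin{equation}\label{eq:model}
\bar r=r_1+b\lambda,\qquad
\bar f=\frac{\lambda(2r_1-3r_1\lambda-b\lambda^2)}{r_1+b\lambda}.
\end{equation}
Its mass is $\bar m=\frac12(r_1-r_1^3)$. If $b\neq0$ then
$b^2\bar f=\mu_{\bar m}(\bar r)$, so this is $g_{\bar m}$ in Eddington-Finkelstein
form. If $b=0$ then $\bar f=2\lambda-3\lambda^2$, and it is the Nariai metric. If
$r_1<1$ then $\bar f$ has a first positive zero $\lambda_+$, and
\[
\bar f'(\lambda_+)=-2\kappa<0,\qquad r_2:=\bar r(\lambda_+)\in(0,1).
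\]
Here $r_2$ is the radius of the other horizon of $g_{\bar m}$. If $r_1\geq1$ then
$\bar f$ stays positive until $\bar r$ reaches $0$.

\subsection{The static side}
Call a function of $t$ \emph{negligible} if it is the sum of a function which
tends to $0$ and a function which is integrable at $+\infty$.

\begin{prop}\label{prop:static}
Suppose that $\bar r>0$ and $\bar f>0$ on $(0,\lambda_1]$. Then for large $t$ the
coordinates \eqref{eq:affine} cover $0\leq\lambda\leq\lambda_1$, within any given
distance in $u$ from $H$. Uniformly on this interval
\[
r\to\bar r,\quad r'\to b,\quad Dr\to\tfrac12b\bar f,\quad
|f'-\bar f'|\leq e(t),\quad |f-\bar f|\leq\lambda e(t),
\]
with $e$ negligible. Moreover $|\phi'|\leq CY$ and $|D\phi|\leq C(|a|+Y)$, where
$Y(t)$ is locally Lipschitz, square integrable, tends to $0$, and satisfies
\begin{equation}\label{eq:Y}
\frac d{dt}Y^2\leq-\frac14Y^2+C\big(b^2+o(1)\big)a^2 .
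\end{equation}
\end{prop}

\begin{proof}
Fix $\lambda_2>\lambda_1$ with the same property. For all large $M$ we have
$\bar f'+M\bar f\geq1$ on $[0,\lambda_2]$. For $T$ large let $\zeta(t)$ solve
\[
\frac{d\zeta}{dt}=\min\big(\tfrac12f(t,\zeta),\,\lambda_2-\zeta\big),
\]
with $\zeta(T)>0$ very small. Then $\zeta<\lambda_2$, and the integral curves of
$D$, followed backwards to $t=T$, do not leave $\{0\leq\lambda\leq\zeta(t)\}$. So
this region lies in $\cQ$, with $u$ close to $u_1$. Set
\[
h=e^{-M\lambda}r\phi',\qquad Y(t)=\max_{0\leq\lambda\leq\zeta(t)}|h|.
\]

Assume that $Y\leq\ep$ on $[T,T']$. Let $\eta$ stand for any quantity which, for
fixed $M$, is arbitrarily small when $\ep$ is small and $T$ is large. Integrating
\eqref{eq:nested} from $H$ and using \eqref{eq:onH}, we get
\[
|r-\bar r|+|r'-b|+|Dr-\tfrac12b\bar f|\leq\eta,\qquad
|D\phi|\leq C|a|+CM^{-1}e^{M\lambda}Y,
\]
with $C$ independent of $M$. Consequently $|f''-\bar f''|\leq\eta+C_MY|a|$. By
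\eqref{eq:transport},
\[
Dh=-\tfrac12(f'+Mf)h-e^{-M\lambda}r'D\phi .
\]
Following $D$ backwards from a point where $|h|=Y$, we conclude that almost
everywhere
\[
\frac{dY}{dt}\leq-\Big(\frac12-\eta-\frac CM\Big)Y+C(|b|+\eta)|a|
\leq-\frac14Y+C(|b|+\eta)|a|,
\]
if $M$ is chosen large first. By \eqref{eq:onH} we can arrange that
$Y(T)\leq\ep/4$, and $\|a\|_{L^2(T,\infty)}$ is as small as we wish. So
$Y\leq\ep/2$ on $[T,T']$, and the estimates hold for all $t\geq T$.

The differential inequality now shows that $Y\in L^2$ and $Y\to0$. We may
therefore replace $\eta$ by $o(1)$, which gives \eqref{eq:Y} and the stated
convergence; note that $Y|a|\in L^1$. Finally $f/\lambda\geq c-e(t)$, so
$\zeta\to\lambda_2$.
\end{proof}

In particular, \emph{if $r\geq c$ on $[u_0,u_1]\times[v_0,v_1)$ for some
$u_0<u_1$, then $r_1<1$}. Otherwise $\bar r(\lambda_1)$ could be taken
arbitrarily small.

\subsection{The far side}

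\begin{prop}\label{prop:far}
If $\rN\leq r_1<1$, then $\cQ$ contains no strip beyond $H$. If $\rN<r_1<1$, then
$r\geq\frac12(r_1+\rN)$ on the intersection of $\cQ$ with some strip beyond $H$.
\end{prop}

\begin{proof}
\emph{A lower bound in the degenerate case.} Suppose that $r_1=\rN$ and that $\cQ$
contains a strip beyond $H$. We claim that for each small $\delta>0$ we have
$r\geq\rN-2\delta$ on a smaller strip. We may assume that $r>\rN-\delta$ on $H$ and
on the side $v=v_0$. If the claim fails, there are $v_n\to v_1$ and disjoint
intervals $I_n$ in $u$, accumulating at $u_1$, such that
$r(\cdot,v_n)\leq\rN-\delta$ on $I_n$ and $r(\cdot,v_n)$ falls from $\rN-\delta$ to
$\rN-2\delta$ across $I_n$. For $u\in I_n$ we have $r(u,v_n)<r(u,v_0)$, so
$r(u,\cdot)$ decreases after $v_n$ and stays below $\rN$. By \eqref{eq:r} the fall
of $r^2$ across $I_n$ increases with $v\geq v_n$. For late $v$ there are thus
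arbitrarily many falls of a fixed size below the level $\rN$ on one ray. This
contradicts concavity.

\emph{The main estimate.} Put $\ell=-\lambda\geq0$ and $F=-f$, so that
$D=\pa_t+\frac12F\pa_\ell$. Consider a rectangle $u_1\leq u\leq u_*$,
$T\leq t\leq T'$, contained in $\cQ$. If $r_1=\rN$, assume that $r\geq\rN-2\delta$
on it. Let
\[
h=(1+\ell)^{9/8}\phi_\ell,\qquad Y(t)=\max_{u_1\leq u\leq u_*}|h|,
\]
and assume that $Y\leq\ep$. In this proof $o(1)$ denotes quantities which are
uniformly small when $\ep$ and $\delta$ are small and $T$ is large.

Fix $t$, and extend $\phi_\ell$ by zero to all $\ell\geq0$. Since
$\int(1+\ell)\phi_\ell^2\,d\ell=o(1)$, iteration of the Volterra equations gives
solutions of $y_{\ell\ell}=-\phi_\ell^2y$ with
\[
y_1=1+o(1),\quad (1+\ell)\pa_\ell y_1=o(1),\qquad y_2(0)=0,\quad
\pa_\ell y_2=1+o(1).
\]
By \eqref{eq:onH}, $r=(r_1+o(1))y_1+\alpha y_2$ with $\alpha=-b+o(1)$. If
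$r_1>\rN$ then $\alpha>0$. If $r_1=\rN$ and $\alpha<0$, the lower bound on $r$
gives $(1+\ell)\alpha=o(1)$ on the rectangle. So in all cases, with
$\alpha_+=\max(\alpha,0)$ and $\rho=r_1+\alpha_+\ell$,
\begin{equation}\label{eq:rho}
r=(1+o(1))\rho,\qquad r_\ell=\alpha_++o(1)\frac\rho{1+\ell}.
\end{equation}
Integrating \eqref{eq:nested} gives
\[
Dr=\ell q(\rho)+o(1)(1+\ell)\rho,\qquad
q(\rho)=\frac12\Big(\rho+r_1-\frac{1-r_1^2}\rho\Big).
\]
The function $q$ is increasing, and $0\leq q\leq\rho$ for $\rho\geq r_1$. Also
$(1+\ell)^{9/8}\int_0^\ell s(1+s)^{-9/8}ds\leq\frac87\ell^2$. Hence
\begin{equation}\label{eq:Dphi-far}
r|D\phi|\leq C|a|+
\Big(\frac87\ell^2q+o(1)(1+\ell)^2\rho\Big)(1+\ell)^{-9/8}Y.
\end{equation}
Since $1+2(\rho-r_1)q=\rho^2+2\bar m/\rho$, the last equation in
\eqref{eq:nested} becomes
\begin{equation}\label{eq:F}
F_{\ell\ell}=2+4\bar m\rho^{-3}+o(1)+O\big(Y|a|(1+\ell)^{-9/8}\big),
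\qquad 0<4\bar m\rho^{-3}\leq4.
\end{equation}
On $H$ we have $F=0$ and $F_\ell=2$. Therefore $(1+\ell)F_\ell-F\geq(1+\ell)^2$ and
$F\leq3(1+\ell)^2$, both up to errors $o(1)(1+\ell)^2+CY|a|(1+\ell)$.

By \eqref{eq:transport},
\[
Dh+\Big(\frac{(1+\ell)F_\ell-\frac98F}{2(1+\ell)}+\frac{Dr}r\Big)h
=-(1+\ell)^{9/8}\,\frac{r_\ell}r\,D\phi .
\]
The coefficient of $h$ is at least
$(\frac5{16}-o(1))(1+\ell)+\ell q/\rho-CY|a|$. By \eqref{eq:rho},
\eqref{eq:Dphi-far} and $\alpha_+\ell\leq\rho$, the right side is bounded in
absolute value by
\[
\Big(\frac87\,\frac{\ell q}\rho+o(1)(1+\ell)\Big)Y+C(1+\ell)^{1/8}|a|.
\]
Now $q\leq\rho$ and $\frac5{16}-\frac17>\frac18$. So at a point where $|h|=Y$ we
have $D|h|\leq-\frac18(1+\ell)Y+C(1+\ell)^{1/8}|a|$, and consequently
\[
\frac d{dt}Y^2\leq-\frac18Y^2+Ca^2 .
\]
Choose $T$ large and then $u_*-u_1$ small. As in Proposition~\ref{prop:static},
the assumption $Y\leq\ep$ is recovered, whatever $T'$ is.

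The second assertion now follows from \eqref{eq:rho}. If $\cQ$ contained a strip,
then along the ray $u=u_*$ equation \eqref{eq:F} would give
$d\ell/dt=F/2\geq\ell^2/4-CY|a|\ell$ for all $t\geq T$, with $Y|a|\in L^1$. So
$\ell$ would become infinite at a finite value of $t$, which is absurd.
\end{proof}

\section{Asymptotics at temporal infinity}\label{sec:temporal}

Let $p$ be a first singular point of type $\cT$, say with $H_1$ a horizon. We use
the notation of Section~\ref{sec:horizon} for $H_1$. Since $r\geq c$ on $R$, we
have $r_1<1$, so $0<\bar m\leq\mN$. Once $H_2$ is known to be a horizon, the
corresponding objects for $H_2$ carry a tilde.

\begin{thm}\label{thm:temporal}
The ray $H_2$ is a horizon, and its limiting radius is $r_2$. There are
$\sigma>0$ and $\phi_\infty$ such that, for all $\lambda_1<\lambda_+$ and all
$j,k$,
\begin{equation}\label{eq:decay}
\big|\pa_t^j\pa_\lambda^k(f-\bar f,\ r-\bar r,\ \phi-\phi_\infty)\big|
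\leq Ce^{-\sigma t}\qquad\text{on }0\leq\lambda\leq\lambda_1,
\end{equation}
and the same holds in the coordinates $(\tilde t,\tilde\lambda)$. For suitable
$\lambda_1<\lambda_+$ and $\tilde\lambda_1<\tilde\lambda_+$ the two charts cover
$J^-(p)\setminus\{p\}$ near $p$. They overlap along a timelike curve on which
$c\leq d\tilde t/dt\leq C$.
\end{thm}

The proof occupies this section.

\subsection{Reaching the second horizon}
Let $\delta>0$ be small. Let $\lambda_0$ be the solution of
$\bar f(\lambda_0)=\delta$ near $\lambda_+$, and fix
$\lambda_1\in(\lambda_0,\lambda_+)$. Define a curve
$\Gamma=\{\lambda=\lambda_\Gamma(t)\}$ by
\[
d\lambda_\Gamma/dt=\tfrac12\big(f(t,\lambda_\Gamma)-\delta\big),
\]
starting from $\lambda_0$ at a late time. Since $\bar f'(\lambda_0)<0$,
Proposition~\ref{prop:static} gives $\lambda_\Gamma\to\lambda_0$. The curve is
timelike. Each ray $u=\mathrm{const}<u_1$ near $H_1$ crosses it, because
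$D\log\lambda\geq c-e(t)$ for $\lambda\leq\lambda_1$. So $\Gamma$ ends at $p$.

We now use $v=t$ as a coordinate, and reparametrize $u$ so that $u=v$ on $\Gamma$.
The region between $\Gamma$ and $H_2$ becomes $\{u\leq v<\infty\}$. On $\Gamma$ we
have $\Omega^2=\delta$, $\phi_u=-\frac12\delta\phi'$ and $\phi_v=D\phi$. So
Proposition~\ref{prop:static} gives
\begin{equation}\label{eq:onGamma}
\phi_u,\phi_v\in L^2(dt),\quad \Omega^{-2}r_v\to\tfrac12b,\quad
\psi_v=-\kappa+O(\delta)+\text{negligible}\qquad\text{on }\Gamma.
\end{equation}

\begin{lemma}\label{lem:wedge}
There is $C_1$ such that, if $\delta$ is small and then $T$ is large,
\begin{equation}\label{eq:wedge}
\Omega^2\leq C_1\delta e^{-\kappa(v-u)/2},\qquad r\leq2\qquad
\text{for }T\leq u\leq v<\infty.
\end{equation}
\end{lemma}

\begin{proof}
Let $c_0$ be a lower bound for $r$ on $R$ and put $C_1=8/c_0$. Assume the bound
for $\Omega^2$ on a triangle $T\leq u\leq v\leq T'$. Then
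$\int\Omega^2dv\leq C\delta$ along each ray, so concavity and
\eqref{eq:onGamma} give $r\leq r|_\Gamma+C\delta\leq2$. By \eqref{eq:r},
\[
\begin{split}
|rr_v|(u,v)&\leq|rr_v|(T,v)+C\delta e^{-\kappa(v-u)/2},\\
|rr_u|(u,v)&\leq|rr_u|(u,T')+C\delta e^{-\kappa(v-u)/2}.
\end{split}
\]
The first terms on the right have $L^1$ norm at most $4$, again by concavity.
Thus Lemma~\ref{lem:L1} applies for small $\delta$, with constants independent of
$\delta$, $T$ and $T'$. We use it on the subtriangle $\triangle$ with vertex
$(u,v)$ and opposite side on $\Gamma$. By \eqref{eq:onGamma} and the
Cauchy-Schwarz inequality,
\[
\iint_\triangle|\phi_u\phi_v|\leq\ep(T)(v-u),\qquad\ep(T)\to0\text{ as }T\to\infty.
\]
The first term on the right of \eqref{eq:psi} is positive. So for small $\delta$
and large $T$,
\[
\psi(u,v)=\psi(u,u)+\int_u^v\psi_v(s,s)\,ds-\iint_\triangle\psi_{uv}
\leq\psi(u,u)+\log2-\tfrac34\kappa(v-u).
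\]
This gives the bound for $\Omega^2$ with $C_1/2$ in place of $C_1$. The lemma
follows by continuity in $T'$.
\end{proof}

In particular $r\leq2$ on $H_2$, so $H_2$ is a horizon and
Proposition~\ref{prop:static} applies to it. Fix
$\tilde\lambda_1\in(0,\tilde\lambda_+)$, independently of $\delta$. The coordinate
$\tilde t$ is a function of $u$, and
\begin{equation}\label{eq:tilde-lambda}
\tilde\lambda(u,v)=\frac12\frac{du}{d\tilde t}\int_v^\infty\Omega^2(u,v')\,dv'.
\end{equation}

\begin{lemma}\label{lem:overlap}
If $\delta$ is small, then eventually $c\leq\tilde\lambda\leq C\delta<\tilde\lambda_1$
on $\Gamma$, with $C$ independent of $\delta$. Moreover $d\tilde t/dt$ is bounded
above and below by positive constants on $\Gamma$, and $\tilde r_1=r_2$.
\end{lemma}

\begin{proof}
Integrate along the ray $v=t$, from $u=T$ to $\Gamma$:
\[
A(t)=\int\tilde\lambda\,d\tilde t
=\frac12\int_T^t\!\!\int_t^\infty\Omega^2\,dv\,du .
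\]
By \eqref{eq:wedge}, $A\leq C\delta$. Since $\lambda_1>\lambda_0$ and
$D\log\Omega^2=f'/2$, we have $\Omega^2\geq c$ for $0\leq v-u\leq c$. So $A\geq c$,
where $c$ may depend on $\delta$.

The initial value of $\tilde\lambda$ on this ray tends to $0$ as $t\to\infty$. As
long as $\tilde\lambda\leq\tilde\lambda_1$, Proposition~\ref{prop:static} shows that
$d\log\tilde\lambda/d\tilde t$ lies between two positive constants, up to a
negligible error. So the integral of $\tilde\lambda$ up to a given point is at most
$C\tilde\lambda$ at that point, and after a unit of time it is at least
$C^{-1}\tilde\lambda$. The two bounds on $A$ give the two bounds on
$\tilde\lambda|_\Gamma$. On $\Gamma$ the integral in \eqref{eq:tilde-lambda} is
bounded above and below, hence so is $d\tilde t/du$. Finally, the limit of $r$ on
$\Gamma$ is within $C\delta$ of both $r_2$ and $\tilde r_1$, and $\delta$ is
arbitrary.
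\end{proof}

From now on $\delta$ is fixed. The region between $H_1$ and $\Gamma$ lies in
$\{\lambda\leq\lambda_1\}$, and the region between $\Gamma$ and $H_2$ lies in
$\{\tilde\lambda\leq\tilde\lambda_1\}$. The two limiting masses agree.

\subsection{Exponential decay}
Use $\Gamma$ to regard $\tilde a$ and $\tilde Y$ as functions of $t$, and set
\[
G=Y^2+\tilde Y^2,\qquad P=a^2+\tilde a^2,\qquad \cE(t)=\int_t^\infty P\,ds.
\]
Either $b=\tilde b=0$, or $b$ and $\tilde b$ have opposite signs. By \eqref{eq:Y},
\begin{equation}\label{eq:G}
dG/dt\leq-cG+C\big(b^2+\tilde b^2+o(1)\big)P .
\end{equation}
On $\Gamma$ the vector field $D$ is a bounded multiple of $\pa_{\tilde\lambda}$, so
$|D\phi|\leq C\tilde Y$ there. Integrating $(rD\phi)'=-Dr\,\phi'$ from $\Gamma$ to
$H_1$ gives $|a|\leq C(Y+\tilde Y)$. By symmetry,
\begin{equation}\label{eq:P}
P\leq CG.
\end{equation}
If $b=0$, then \eqref{eq:G} and \eqref{eq:P} show that $G$ decays exponentially.

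Suppose $b\neq0$. By \eqref{eq:m}, $m_t=r^2r'a^2$ on $H_1$, with $r'\to b$, and
similarly on $H_2$. So the mass approaches $\bar m$ from opposite sides on the two
horizons, and
\[
\big|\,m|_{H_1}(t)-m|_{H_2}(\tilde t\,)\big|\geq c\,\cE(t).
\]
These two points are joined by two null segments which meet on $\Gamma$. On the
first $m'=r^2Dr\,\phi'^2$, and similarly on the second. Hence $\cE\leq CG$. For
large $C'$, \eqref{eq:G} now gives
\[
\frac d{dt}(G+C'\cE)\leq-cG\leq-c'(G+C'\cE).
\]

In both cases, by \eqref{eq:P}, there is $\sigma\in(0,\frac18)$ with
$a=O(e^{-\sigma t})$ and $\tilde a=O(e^{-\sigma\tilde t})$. By \eqref{eq:flux} and
\eqref{eq:transport}, $r$ and the quantities in \eqref{eq:onH} converge on $H_1$ at
this rate. For any $\lambda_1<\lambda_+$, \eqref{eq:Y} and \eqref{eq:nested} then
show that
\begin{equation}\label{eq:list}
\phi',\quad r-\bar r,\quad r'-b,\quad Dr-\tfrac12b\bar f,\qquad D\phi,\quad
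f''-\bar f''
\end{equation}
are $O(e^{-\sigma t})$ on $[0,\lambda_1]$. So $\phi$ converges at this rate to a
constant, which is the same in both charts.

\subsection{Higher derivatives}
Let $w_k=\pa_\lambda^k(r\phi')$. Differentiating \eqref{eq:transport} and using
\eqref{eq:nested}, we find that $Dw_k+\frac12(k+1)f'w_k$ is a polynomial in
$r^{\pm1}$, $r'$, $Dr$, $D\phi$ and $w_0,\dots,w_{k-1}$. Each of its terms contains
$D\phi$ or one of these $w_i$. For large $t$ we now have $f\geq0$ and
$f'+Mf\geq\frac12$ on $[0,\lambda_1]$. So $e^{-(k+1)M\lambda}w_k$ is damped along
$D$ at a rate of at least $\frac14$. By induction $w_k=O(e^{-\sigma t})$. Hence all
$\lambda$-derivatives of \eqref{eq:list} are $O(e^{-\sigma t})$, and likewise in the
second chart.

Decrease $\sigma$ once, so that on $\Gamma$ the bounds just obtained in either
chart are $O(e^{-\sigma t})$ and $O(e^{-\sigma\tilde t})$. Assume that
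$\pa_t^ia=O(e^{-\sigma t})$ for $i\leq j$. By \eqref{eq:nested},
\eqref{eq:transport} and $r_{tt}-r_t=-ra^2$ on $H_1$, the derivatives
$\pa_t^i\pa_\lambda^k$ of the quantities \eqref{eq:list} are $O(e^{-\sigma t})$ for
$i\leq j$. For the first four quantities this also holds for $i=j+1$. Along a ray
$u=\mathrm{const}$ we have $D=\gamma\pa_{\tilde\lambda}$, with
$D\log|\gamma|=f'/2$ and $\gamma$ bounded on $\Gamma$. So the estimates in the
second chart give $D^{j+2}\phi=O(e^{-\sigma t})$ on $\Gamma$. Apply $D^{j+1}$ to
\[
D\phi=r^{-1}\Big(r|_{H_1}\,a-\int_0^\lambda Dr\,\phi'\,d\lambda\Big)
\]
and evaluate on $\Gamma$. The only term not yet estimated is
$r^{-1}r|_{H_1}\pa_t^{j+1}a$, so it is $O(e^{-\sigma t})$ too. Induction on $j$
gives \eqref{eq:decay}, and Theorem~\ref{thm:temporal} is proved.

\section{The future boundary}\label{sec:boundary}

We first show that $\cB$ is not empty.

\begin{prop}\label{prop:finite}
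If $\cQ$ is the whole half plane, then $\phi$ is constant.
\end{prop}

\begin{proof}
Periodicity says that $r(u+L,v)=r(u,v+L)$. If $r_v<0$ at some point
$(u_*,v_*)$, then $r(u_*+L,v)<r(u_*,v)$ for $v\geq v_*$. By concavity and
periodicity $r_u<0$ for large $u+v$, and then likewise $r_v<0$. So there are two
cases: either $r_u,r_v\geq0$ everywhere, or $r_u,r_v<0$ for large $u+v$. In both,
$r$ tends monotonically and uniformly to a limit $r_\infty$ as $u+v\to\infty$.

In the first case no ray is complete. Indeed, if $r_\infty=\infty$ this would
contradict Lemma~\ref{lem:I}. Otherwise the ray would be a horizon with $r_1<1$.
It would have $b\leq0$ by \eqref{eq:onH}, contrary to
Proposition~\ref{prop:far}. So by \eqref{eq:Ray}, $r_\infty<\infty$ and $\phi$ has
finite variation along each ray. In the second case $r_\infty\geq\rN$, since
otherwise \eqref{eq:r} would give $rr_u\leq-c$ for large $u+v$.

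Thus $c\leq r\leq C$ in both cases, and $3r^2-1$ does not change sign for large
$u+v$. Let $S_n=[0,L]\times[nL,(n+1)L]$. The future sides of $S_n$ are identified
with the past sides of $S_{n+1}$. Let $d_n$ be the variation of $r$ along either
past side of $S_n$, so $\sum d_n<\infty$. Let $X_n$ be the integral $I$ of
Lemma~\ref{lem:L1} over the two past sides. By \eqref{eq:r}, $rr_u$ is monotone in
$v$ and $rr_v$ is monotone in $u$. So that lemma applies on $S_n$ with $k=0$ and
$C_0\leq C(d_n+d_{n+1})$. Together with \eqref{eq:phi} it gives
\[
|X_{n+1}-X_n|\leq C(d_n+d_{n+1})X_n .
\]
If $\phi$ is not constant then $X_n\neq0$, by uniqueness for the wave equation.
Hence $X_n$ has a finite positive limit. This excludes the first case.

In the second case $\iint_{S_n}|\phi_u\phi_v|\leq C$. Integrating \eqref{eq:psi}
from the initial line gives $\psi\geq-Cn^2$ at $(0,nL)$ and at $(nL,0)$. Also $r_u$
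and $r_v$ are bounded, by \eqref{eq:r} and $r>\rN$. Hence
\[
\log(\Omega^{-2}|r_v|)(0,nL)+\log(\Omega^{-2}|r_u|)(nL,0)\leq Cn^2 .
\]
By \eqref{eq:Ray}, $\pa_v\log(\Omega^{-2}|r_v|)=r\phi_v^2/|r_v|$, and similarly for
$u$. By the Cauchy-Schwarz inequality the left side therefore increases by at
least $cX_n^2/d_n$ from $n$ to $n+1$. It follows that
$\sum_{n\leq k<2n}d_k^{-1}\leq Cn^2$. But this sum is at least
$n^2/\sum_{k\geq n}d_k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:finite}, $\cB$ is a periodic achronal Lipschitz graph.
Suppose it contains a null segment. The past end point $p$ of a maximal such
segment is a first singular point, and $\cQ$ contains a strip beyond one of its
rays, say $H_1$. By Lemmas~\ref{lem:S} and \ref{lem:I}, $p$ is of type $\cT$. By
Theorem~\ref{thm:temporal} and Proposition~\ref{prop:far}, $H_1$ is a horizon with
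$r_1<\rN$.

Then $b>0$, so $r_u<0$ on $H_1$ at late times. By concavity $r_u<0$ and $r\leq r_1$
on the strip, if $v_0$ is late. Integrating \eqref{eq:r} over the strip shows that
$\iint\Omega^2<\infty$. It also shows that $rr_u\leq-c$, so $r\geq c$ on the half of
the strip next to $H_1$. On $H_1$ both $r$ and $\phi$ have finite variation, by
Theorem~\ref{thm:temporal}. As in Lemma~\ref{lem:ext}, $\psi_{uv}$ is then
integrable on this half strip. So $\Omega^2(u,v)\geq c\,\Omega^2(u_1,v)$ there. Since
$H_1$ is complete, $\iint\Omega^2=\infty$, a contradiction.

Hence $\cB$ is acausal, and all its points are first singular points. Define
$\cS$, $\cI$, $\cT$ by Lemma~\ref{lem:types}. Then (1)--(3) follow from
Lemmas~\ref{lem:S} and \ref{lem:I} and Theorem~\ref{thm:temporal}.

A ray ends in $\cS$ exactly when $r$ has a negative derivative somewhere on it, so
$\cS$ is open. The points of $\cB$ near $p$ lie in the strips beyond $H_1$ and
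$H_2$. At a point of $\cT$ one limiting radius is in $(0,\rN]$ and the other is in
$[\rN,1)$. So Lemma~\ref{lem:I} shows that $\cI$ is open. Finally let $p\in\cT$
with $r_1<\rN<r_2$. Beyond $H_1$ we have $r\leq r_1$, as above, so the nearby points
of $\cB$ on that side are in $\cS$. Beyond $H_2$ we have $r\geq\frac12(r_2+\rN)$ by
Proposition~\ref{prop:far}, so the nearby points on that side are in $\cI$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SCC}]
Consider a future inextendible timelike geodesic, with proper time $\tau$,
angular momentum $J$ and end point $p\in\cB$. Then
$\Omega^2\dot u\dot v=1+J^2/r^2$. If $p\in\cS$ the Kretschmann scalar tends to
infinity. If $p\in\cI$, then \eqref{eq:Ray}, \eqref{eq:m} and $\mu<0$ give
\[
\ddot r\leq(r-m/r^2)(1+J^2/r^2)\leq Cr
\]
near $p$, so $r$ cannot become infinite in finite time.

Let $p\in\cT$, and suppose that $\tau$ is bounded. In the coordinates
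\eqref{eq:affine},
\begin{equation}\label{eq:geodesic}
\ddot t=-\frac12f'\dot t^2+\frac{J^2r'}{r^3},\qquad
\frac{d\lambda}{dt}=\frac f2-\frac{1+J^2/r^2}{2\dot t^2}.
\end{equation}
From a late point between $H_1$ and $\Gamma$, the geodesic stays in
$\{\lambda\leq\lambda_1\}$ for a $t$-interval of fixed length. On that interval
$1+\dot t$ changes by at most a bounded factor. The proper time remaining tends to
$0$, so $\dot t\to\infty$ at such points. Likewise $d\tilde t/d\tau\to\infty$ at
points between $\Gamma$ and $H_2$. On $\Gamma$ the product of these two derivatives
is comparable to $\dot u\dot v$, which is bounded. So the geodesic eventually stays
on one side of $\Gamma$, say the first. Then $d\lambda/dt=\bar f/2+o(1)$ forces
$\lambda\to0$, and \eqref{eq:geodesic} gives $d\log\dot t/dt\to-1$. This
contradicts $\dot t\to\infty$.

The same alternative holds towards the past. In a proper $C^2$ extension some
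timelike geodesic would leave the development in finite time, and the Kretschmann
scalar would be bounded along it; see for instance \cite{Ringstrom}. So there is no
such extension.
\end{proof}

\section{Generic data}\label{sec:generic}

We need two facts about a single Nariai point, and then a way to perturb it. In
this section $u$ and $v$ are the original coordinates, up to affine changes, and
$|dr|$, $|d\phi|$ refer to coordinate derivatives.

\begin{lemma}\label{lem:Nariai}
Let $p=(u_1,v_1)$ be a Nariai point. There is $\sigma>0$ such that, after
multiplying $u$ by a constant and with $s=(u_1-u)+(v_1-v)$,
\[
\tfrac34s^2\Omega^2\to1,\qquad |r-\rN|+s|dr|+s|d\phi|=O(s^\sigma)\qquad\text{at }p.
\]
\end{lemma}

\begin{proof}
We decrease $\sigma$ as needed. By Theorem~\ref{thm:temporal}, $K-3$ decays
exponentially in both charts. Fix a late ray $u=\mathrm{const}<u_1$. Between it and
$H_1$, \eqref{eq:wedge} and Lemma~\ref{lem:overlap} show that $\lambda$ is bounded
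and that $\int|K-3|\,d\lambda=O(e^{-\sigma t})$ at fixed $t$. Since $f''=-2K$, we
have $f'=\bar f'+O(e^{-\sigma t})$ and $f=\bar f+O(\lambda e^{-\sigma t})$ in this
whole region, with $\bar f=2\lambda-3\lambda^2$. Along the fixed ray
$D\lambda=f/2$, so $\lambda\to\frac23$ exponentially. Hence
$D\log\hat\Omega^2=-1+O(e^{-\sigma t})$, where $\hat\Omega^2=\Omega^2\,dv/dt$. As
$\Omega$ has a positive limit on this ray, $dv/dt$ and $V=v_1-v$ are both
asymptotic to the same multiple of $e^{-t}$.

Let $U=u_1-u$ and $y=\lambda/(2-3\lambda)$, so that $\bar f=4y(1+3y)^{-2}$. For
$\lambda\leq\lambda_1<\frac23$ we have
\[
D\log(e^{-t}y/U)=O(e^{-\sigma t}),\qquad
D\log(U\hat\Omega^2/\bar f)=O(e^{-\sigma t}).
\]
As $U\to0$ at fixed $t$, the first ratio has a positive limit and the second tends
to $1$. So at $p$ we have $3y\sim c_1U/V$ for a constant $c_1>0$, and
\[
\Omega^2\sim\frac{\bar f}{UV}\sim\frac43\,\frac{c_1}{(c_1U+V)^2}.
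\]
This holds on every region $U\leq CV$. There $s$ is comparable to $e^{-t}$, and
$\lambda_u$ and $dt/dv$ are $O(1/s)$. So the bounds on $r$ and $\phi$ follow from
\eqref{eq:decay}. The regions $V\leq CU$ are symmetric, and the constants agree on
the overlap.
\end{proof}

\begin{lemma}\label{lem:z}
Let $p$ be a Nariai point for data in $\cX$. Then there is $z\in\cQ$, with
$\mu(z)<0$, which is spacelike to $p$ and to all its translates.
\end{lemma}

\begin{proof}
If $\cS\cup\cI$ is not empty, take $z$ in the past of one of its points and close
to it. Otherwise every point of $\cB$ is a Nariai point. Then $r_u,r_v\geq0$,
$r\leq\rN$ and $\mu\leq0$ on $\cQ$. Suppose that $\mu=0$ on the complement $W$ of
$J^-(p)$ and its translates. Near each point of a dense subset of $W$ one of $r_u$,
$r_v$ vanishes identically. So $r=\rN$ on $W$ by \eqref{eq:r}, and $d\phi=0$ on $W$
by \eqref{eq:Ray}.

Thus $d\phi=0$ on the future sides of a small rectangle $R$ at $p$. By
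\eqref{eq:r}, $r_u$ and $r_v$ are bounded on $R$. So $Z,\Theta\in L^1$ by
Lemma~\ref{lem:L1}. Integrating \eqref{eq:phi} from the future sides gives
$\|Z\|_{L^1}\leq\frac12\|\Theta\|_{L^1}\leq\frac14\|Z\|_{L^1}$ if $R$ is small.
Hence $d\phi=0$ on $W$ and on the translates of $R$. Their union contains a Cauchy
curve, so $\phi$ is constant, which is excluded.
\end{proof}

Given $\sigma\in(0,\frac12]$ we shall choose small numbers $\eta(\sigma)$ and
$\rho(\sigma)$ in Lemma~\ref{lem:Holder}. An \emph{index} $\iota$ consists of
rational numbers $\sigma$ and $0<\rho\leq\rho(\sigma)$, increasing rational affine
changes of $u$ and of $v$, and a rational point $z$. We require that, in the new
coordinates, the square $[-\frac12,\rho]^2$ and the point $z$ lie to the future of
the initial line, and that they and all their translates are mutually spacelike.
Let $E$ be the union of the two past sides of the square. Let $\cN_\iota$ be the
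set of data in $\cX$ such that
\begin{itemize}
\item[(a)] $E\cup\{z\}\subset\cQ$ and $\mu(z)<0$;
\item[(b)] there is $p=(u_p,v_p)\in[-\rho,\rho]^2$ such that
$R_p=[-\frac12,u_p)\times[-\frac12,v_p)$ lies in $\cQ$, and on $R_p$, with
$s=(u_p-u)+(v_p-v)$,
\begin{equation}\label{eq:near-Nariai}
|\tfrac34s^2\Omega^2-1|\leq\eta,\qquad |r-\rN|+s|dr|+s|d\phi|\leq\eta s^\sigma.
\end{equation}
\end{itemize}
By Lemmas~\ref{lem:Nariai} and \ref{lem:z}, all data with a Nariai point belong to
one of these countably many sets: magnify the coordinates, and then take $\rho$
small and the origin close to $p$.

By Cauchy stability (a) is an open condition. Within it (b) is closed. Indeed, if
the data and the points $p$ converge, then \eqref{eq:near-Nariai} holds on
$\cQ\cap R_p$ for the limit, and Lemma~\ref{lem:ext} shows that $R_p$ does not meet
$\cB$. So it suffices to prove that $\cN_\iota$ has empty interior.

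\begin{lemma}\label{lem:family}
Let $\mathbf d\in\cX$ satisfy (a). For small $\ep\geq0$ there are
$\mathbf d_\ep\in\cX$, tending to $\mathbf d$ as $\ep\to0$, whose solutions equal
$(\Omega,(1+\ep)r,\phi)$ on $E$. Here $(\Omega,r,\phi)$ is the solution for
$\mathbf d$.
\end{lemma}

\begin{proof}
Prolong both segments of $E$ slightly at each end. Since \eqref{eq:Ray} is linear
in $r$, the stated values are admissible characteristic data. They determine a
solution in a fixed neighborhood of $E$, which tends to the given one as
$\ep\to0$. Choose a periodic spacelike curve $\Sigma\subset\cQ$ through $z$,
containing an arc $\Sigma_0$ which lies in this neighborhood and has $E$ in its
future domain of dependence. The level curves of $r$ are spacelike near $z$. So we
can arrange that on a short arc $\Sigma_1\ni z$, disjoint from $\Sigma_0$, we have
$\mu<0$ and the derivative $r_x$ of $r$ along $\Sigma$ takes both signs. By Cauchy
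stability it is enough to extend the perturbed data from $\Sigma_0$ to a small
periodic perturbation on $\Sigma$ which solves the constraints.

By \eqref{eq:r} and \eqref{eq:Ray}, the constraints are a regular system of
ordinary differential equations for $(r,r_u,r_v)$. In it $\Omega$, $\phi$ and their
normal derivatives are free. Cut off the perturbation of the free functions just
outside $\Sigma_0$. Then solve the system from both ends of $\Sigma_0$ until a
little way into $\Sigma_1$.

On $\Sigma_1$, where $r_ur_v>0$, the constraints can be solved in another way.
Choose $r$, $\phi$ and their normal derivatives freely, and solve
\begin{equation}\label{eq:mass-ODE}
m_x=\tfrac12r^2\Big(1-r^2-\frac{2m}r\Big)Q,\qquad
Q=\frac{\phi_u^2}{r_u}u_x+\frac{\phi_v^2}{r_v}v_x .
\end{equation}
Put $\Omega^2=-4r_ur_v/\mu$, and read off $\Omega_u$ and $\Omega_v$ from
\eqref{eq:r} and \eqref{eq:Ray}. Their compatibility with the derivative of
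$\Omega$ along $\Sigma$ is \eqref{eq:mass-ODE}, by \eqref{eq:m}. We interpolate $r$
and its normal derivative across $\Sigma_1$ in this way. It remains to match $m$ at
the far end, and the mismatch tends to $0$ with $\ep$.

Add $-\chi/u_x$ to $\phi_u$ and $\chi/v_x$ to $\phi_v$, with $\chi$ supported in the
middle part of $\Sigma_1$. This leaves $\phi_x$ unchanged, and adds to $Q$ the term
\[
2\chi\Big(\frac{\phi_v}{r_v}-\frac{\phi_u}{r_u}\Big)
+\frac{r_x}{u_xv_xr_ur_v}\chi^2 .
\]
Consider $\ep=0$. If the coefficient of $\chi$ is not identically zero we use the
first term, and otherwise the second, where $r_x$ takes both signs. Either way
there are arbitrarily $\CI$-small $\chi$ which increase $Q$, and others which
decrease it. As $\mu<0$, they move the final mass in opposite directions. For small
$\ep$ the intermediate value theorem gives a $\chi$ which matches the masses, and it
can be chosen to tend to $0$ with $\ep$.
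\end{proof}

Suppose that $\mathbf d$ is an interior point of $\cN_\iota$. Then
$\mathbf d_\ep\in\cN_\iota$ for $0\leq\ep\leq\ep_0$, with $0<\ep_0\leq\eta$. For each
such $\ep$ choose a point $p$ as in (b), and put $x(\ep)=v_p-u_p$.

\begin{lemma}\label{lem:Holder}
If $\eta(\sigma)$ and $\rho(\sigma)$ are small enough, then
\[
|\hat\ep-\ep|\leq C|x(\hat\ep)-x(\ep)|^{1+3\sigma/4},\qquad
\ep,\hat\ep\in[0,\ep_0].
\]
\end{lemma}

\begin{proof}
Let $\Delta=\hat\ep-\ep>0$, and mark the objects belonging to $\hat\ep$ by a hat. Put
$\gamma=\sigma/4$ and $d=|u_{\hat p}-u_p|+|v_{\hat p}-v_p|\leq4\rho$. We choose $N$
large depending on $\gamma$, then $\eta$ small, and then $\rho$ small. We work on
$R_p\cap R_{\hat p}\cap\{s\geq Nd\}$, where $\hat s/s=1+O(1/N)$. If $d=0$, replace
$Nd$ by an arbitrarily small positive number. By \eqref{eq:r}, \eqref{eq:phi},
\eqref{eq:psi} and \eqref{eq:near-Nariai}, the differences $P=\hat r^2-r^2$,
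$\Psi=\hat\psi-\psi$ and $\Phi=\hat\phi-\phi$ satisfy
\begin{align*}
P_{uv}&=\big(2+O(\eta+N^{-1})\big)s^{-2}P+O(\eta s^{\sigma-2})\Psi,\\
\Psi_{uv}&=\big(2+O(\eta+N^{-1})\big)s^{-2}\Psi+O(s^{-2})P+O(\eta s^{-1})|d\Phi|,\\
\Phi_{uv}&=O(\eta s^{-1})\big(|d\Phi|+|dP|+s^{-1}|P|\big).
\end{align*}
On $E$ we have $\Phi=0$, $\Psi=O(\Delta)$ and $P=(\frac23+O(\eta))\Delta$, and the
tangential derivative of $P$ is $O(\Delta)$.

Let $\|w\|=\sup s^{1+\gamma}|w|$. The integral of $2s^{-3-\gamma}$ over the past of a
point is at most $2s^{-1-\gamma}/((1+\gamma)(2+\gamma))$. So for some
$\theta=\theta(\gamma)<1$,
\begin{align*}
\|P\|&\leq C\Delta+\theta\|P\|+C\eta\|\Psi\|,\\
\|\Psi\|&\leq C\Delta+\theta\|\Psi\|+C\|P\|+C\eta\|s\,d\Phi\|,\\
\|s\,dP\|&\leq C\Delta+C\|P\|+C\eta\|\Psi\|,\\
\|s\,d\Phi\|&\leq C\eta\big(\|s\,d\Phi\|+\|s\,dP\|+\|P\|\big).
\end{align*}
For small $\eta$ it follows that
\begin{equation}\label{eq:upper}
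|\Psi|\leq C\Delta s^{-1-\gamma},
\end{equation}
with $C$ depending only on $\gamma$.

Next we claim that
\begin{equation}\label{eq:lower}
P>\tfrac1{20}\Delta s^{\gamma-1}.
\end{equation}
This holds on $E$. Suppose equality occurs at some point, and take such a point
with $s$ maximal. The integral of $(1-\gamma)(2-\gamma)s^{\gamma-3}$ over the
rectangle between $E$ and this point is at least $s^{\gamma-1}-5$. Moreover
$2/((1-\gamma)(2-\gamma))\geq1+\frac32\gamma$. Integrating the equation for $P$, and
using \eqref{eq:upper} and $\sigma\geq2\gamma$, we get
\[
P\geq\tfrac12\Delta+\tfrac1{20}(1+\gamma)\Delta(s^{\gamma-1}-5)
-C\eta\Delta s^{\gamma-1}>\tfrac1{20}\Delta s^{\gamma-1}.
\]
This contradiction proves \eqref{eq:lower}.

On the other hand $|P|\leq Cs^\sigma$ by \eqref{eq:near-Nariai}. So $d\neq0$.
Evaluating at $p-\frac12(Nd,Nd)$, where $s=Nd$, we obtain
\begin{equation}\label{eq:Delta}
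\Delta\leq C(Nd)^{1+\sigma-\gamma}.
\end{equation}
At the same point \eqref{eq:upper} and \eqref{eq:Delta} give
$|\Psi|\leq C(Nd)^{\sigma/2}$, while \eqref{eq:near-Nariai} gives
$\Psi=2\log(s/\hat s)+O(\eta)$. Hence
\[
|\hat s-s|\leq CNd\big(\eta+(Nd)^{\sigma/2}\big)\leq\tfrac12d.
\]
But $d=\max(|\hat s-s|,\,|x(\hat\ep)-x(\ep)|)$. So $d=|x(\hat\ep)-x(\ep)|$, and
\eqref{eq:Delta} is the desired estimate.
\end{proof}

Divide $[-2\rho,2\rho]$ into $n$ equal intervals. By Lemma~\ref{lem:Holder} their
preimages under $x$ have diameters $O(n^{-1-3\sigma/4})$. They cover $[0,\ep_0]$,
which is impossible for large $n$. So each $\cN_\iota$ is nowhere dense, and the
data with a Nariai point form a meagre set. For all other data
Theorem~\ref{thm:main} shows that $\cT$ is a closed set of isolated points in the
circle $\cB$, hence finite. This proves Theorem~\ref{thm:generic}.

\begin{rem}
The exceptional set is not empty. Consider spatially homogeneous data for which $r$
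and $\phi$ have positive time derivatives. They form a connected set, and for each
of them all points of $\cB$ are of one type. The type is $\cS$ exactly when $r$
decreases at some time. It is $\cI$ exactly when $r>\rN$ and $r$ increases at some
time. Both conditions are open and both occur; for the first, start just before a
maximum of $r$. So for some of these data $\cB=\cT$, and then every point of $\cB$
is a Nariai point.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AR} H. Andr\'easson and H. Ringstr\"om, \emph{Proof of the cosmic no-hair
conjecture in the $\mathbb T^3$-Gowdy symmetric Einstein-Vlasov setting}, J. Eur.
Math. Soc. \textbf{18} (2016).

\bibitem{Beyer} F. Beyer, \emph{Non-genericity of the Nariai solutions, I and II},
Classical Quantum Gravity \textbf{26} (2009).

\bibitem{BH} J.-F. Bony and D. H\"afner, \emph{Decay and non-decay of the local
energy for the wave equation on the de Sitter-Schwarzschild metric}, Comm. Math.
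Phys. \textbf{282} (2008).

\bibitem{Bousso} R. Bousso, \emph{Proliferation of de Sitter space}, Phys. Rev. D
\textbf{58} (1998).

\bibitem{CY} P. Chesler and L. Yaffe, \emph{Numerical solution of gravitational
dynamics in asymptotically anti-de Sitter spacetimes}, J. High Energy Phys. (2014).

\bibitem{Ch87} D. Christodoulou, \emph{A mathematical theory of gravitational
collapse}, Comm. Math. Phys. \textbf{109} (1987).

\bibitem{Ch91} D. Christodoulou, \emph{The formation of black holes and
singularities in spherically symmetric gravitational collapse}, Comm. Pure Appl.
Math. \textbf{44} (1991).

\bibitem{CAN} J. L. Costa, A. Alho and J. Nat\'ario, \emph{The problem of a
self-gravitating scalar field with positive cosmological constant}, Ann. Henri
Poincar\'e \textbf{14} (2013).

\bibitem{CNO} J. L. Costa, J. Nat\'ario and P. Oliveira, \emph{Cosmic no-hair in
spherically symmetric black hole spacetimes}, Ann. Henri Poincar\'e \textbf{20}
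(2019).

\bibitem{Daf} M. Dafermos, \emph{The interior of charged black holes and the
problem of uniqueness in general relativity}, Comm. Pure Appl. Math. \textbf{58}
(2005).

\bibitem{DRe} M. Dafermos and A. Rendall, \emph{Strong cosmic censorship for
surface-symmetric cosmological spacetimes with collisionless matter}, Comm. Pure
Appl. Math. \textbf{69} (2016).

\bibitem{DR-Price} M. Dafermos and I. Rodnianski, \emph{A proof of Price's law for
the collapse of a self-gravitating scalar field}, Invent. Math. \textbf{162} (2005).

\bibitem{DR-SdS} M. Dafermos and I. Rodnianski, \emph{The wave equation on
Schwarzschild-de Sitter spacetimes}, arXiv:0709.2766.

\bibitem{GH} G. Gibbons and S. Hawking, \emph{Cosmological event horizons,
thermodynamics, and particle creation}, Phys. Rev. D \textbf{15} (1977).

\bibitem{Hintz} P. Hintz, \emph{Mode stability for the Klein-Gordon equation on
subextremal Kerr-de Sitter spacetimes}, arXiv:2608.25868.

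\bibitem{HPV} P. Hintz, O. Petersen and A. Vasy, \emph{Conditional non-linear
stability of Kerr-de Sitter spacetimes in the full subextremal range},
arXiv:2508.06620.

\bibitem{HV} P. Hintz and A. Vasy, \emph{The global non-linear stability of the
Kerr-de Sitter family of black holes}, Acta Math. \textbf{220} (2018).

\bibitem{Kommemi} J. Kommemi, \emph{The global structure of spherically symmetric
charged scalar field spacetimes}, Comm. Math. Phys. \textbf{323} (2013).

\bibitem{LR} P. G. LeFloch and L. Rozoy, \emph{Schwarzschild-de Sitter space is not
rigid}, arXiv:2611.31019.

\bibitem{MSV} R. Melrose, A. S\'a Barreto and A. Vasy, \emph{Asymptotics of
solutions of the wave equation on de Sitter-Schwarzschild space}, Comm. Partial
Differential Equations \textbf{39} (2014).

\bibitem{Ozuch} T. Ozuch, \emph{Positive Einstein metrics on infinitely many
four-manifolds}, arXiv:2610.08052.

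\bibitem{Ringstrom} H. Ringstr\"om, \emph{The Cauchy problem in general
relativity}, European Mathematical Society, 2009.

\bibitem{Tapia} M. Tapia del Moral, \emph{Gravitational collapse to extremal black
holes with $\Lambda>0$: counterexamples to the third law without charge},
arXiv:2611.34542.

\bibitem{Wald} R. Wald, \emph{Asymptotic behavior of homogeneous cosmological
models in the presence of a positive cosmological constant}, Phys. Rev. D
\textbf{28} (1983).

\end{thebibliography}

\end{document}
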